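\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\zh}{\widehat{\mathbb Z}}
\newcommand{\gt}{\widehat{\mathrm{GT}}}
\newcommand{\Ph}{\widehat P}
\newcommand{\Fh}{\widehat F_2}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ff}{\mathfrak f}
\newcommand{\nil}{\mathrm{nil}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

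\begin{document}

\title[The pro-nilpotent image of $\gt$]{The pro-nilpotent image of the profinite Grothendieck--Teichm\"uller group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the profinite Grothendieck--Teichm\"uller group and the absolute Galois group of $\Q$ induce the same automorphisms of the pro-nilpotent fundamental groups of the curves $\mathbb P^1-\{0,\mu_N,\infty\}$. In particular, they have the same pro-$\ell$ image for every prime $\ell$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Fh$ be the geometric fundamental group of $\mathbb P^1-\{0,1,\infty\}$, free on loops $x,y$ around $0,1$. The Grothendieck--Teichm\"uller group $\gt$ (\cite{Dr}, \cite{I94}) consists of the automorphisms
\[
x\mapsto x^\lambda,\qquad y\mapsto f^{-1}y^\lambda f
\qquad(\lambda\in\zh^\times,\ f\in[\Fh,\Fh])
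\]
that satisfy Drinfeld's three relations. In \cite{MN}, A.~Minamide and H.~Nakamura identified it with $\Out(\widehat{\mathcal B}_n)$ for each $n\ge4$, where $\widehat{\mathcal B}_n$ is the profinite braid group modulo its center. The main question about this group is whether the embedding
\[
G_\Q\hookrightarrow\gt,\qquad \tau\mapsto(\chi(\tau),f_\tau),
\]
is onto. We answer it on pro-nilpotent quotients.

For $N\ge1$, let $K_N\subset\Fh$ be the kernel of the map to $\Z/N\Z$ with $x\mapsto1$, $y\mapsto0$. It is the fundamental group of $\mathbb P^1-\{0,\mu_N,\infty\}$. Write $K_N^\nil=\prod_\ell K_N^{(\ell)}$ for its maximal pro-nilpotent quotient.

\begin{mainthm}
For every $(\lambda,f)\in\gt$ there is $\tau\in G_\Q$ such that
\[
\lambda=\chi(\tau),\qquad f=f_\tau\ \text{ in } K_N^\nil\ \text{ for all } N\ge1 .
\]
In particular, $\gt$ and $G_\Q$ have the same image in $\Aut(F_2^{(\ell)})$ for every prime $\ell$.
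\end{mainthm}

Thus the image of Ihara's pro-$\ell$ Galois representation \cite{I86} has a purely group-theoretic description, for regular and irregular $\ell$ alike. The equality $G_\Q=\gt$ itself is not proved here. Nor do we treat the group, possibly larger than our image, obtained by solving Drinfeld's relations in pro-$\ell$ groups.

The proof passes from braid arrangements to arbitrary ones. Let $V$ be a vector space over a field $k\subset\overline\Q$, and let $\Pi_V$ be the geometric fundamental group of the complement of \emph{all} $k$-rational hyperplanes in $\mathbb P(V^*)$. A \emph{$k$-linear extension} of $\sigma\in\gt$ is a functorial family of outer automorphisms $\sigma_V$ of the $\Pi_V$ that induces $\sigma$ on braid groups (Definition \ref{def}). Let $F$ be the field of numbers expressible by radicals over $\Q$.

\begin{mainthm}
\textup{(i)} For every $\sigma\in\gt$ there is $\tau\in G_\Q$ such that $\tau^{-1}\sigma$ has an $F$-linear extension.

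\textup{(ii)} If $\sigma=(\lambda,f)$ has an $F$-linear extension $(\sigma_V)$, then $\lambda=1$, and $\sigma_V$ is trivial in $\Out(\Pi_V^{(\ell)})$ for all $V$ and $\ell$.
\end{mainthm}

Earlier comparisons of the two groups are of three kinds. Y.~Ihara \cite{I99} extended to $\gt$ several properties of the Galois action on the metabelian quotient of $\Fh$. F.~Brown's theorem \cite{Br} and the Deligne--Drinfeld problem concern Zariski closures for $N=1$, which do not determine the compact images. Finally, F.~Pop \cite{P}, Pop--Topaz \cite{PT} and Hoshi--Mochizuki--Tsujimura \cite{HMT} recover $G_\Q$ after imposing infinitely many conditions beyond those defining $\gt$. The use of linear arrangements for this purpose is due to \cite{PT}. In Theorem B (i), compatibility with arrangements is deduced from Drinfeld's relations.

For (i) we use the action of $\gt$ in genus one (\cite{B2}; see also \cite{E}, \cite{MN}, \cite{LNS}). The arithmetic input for (ii) is the following recent theorem of A.~Kupers, D.~Rudenko and I.~Sierra. It combines their presentation of the Goncharov Lie coalgebra \cite{KRS1} with their identification of it with the motivic Lie coalgebra over number fields \cite{KRS2}.

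\begin{thm}[Kupers--Rudenko--Sierra]\label{KRS}
Let $k$ be a number field and $n\ge2$. Let $c$ be a function on the non-constant tuples $x=(x_0,\dots,x_n)\in k^{n+1}$, with values in a $\Q$-vector space. Suppose that $c$ is invariant under translation and cyclic rotation, satisfies the shuffle relations in $x_1,\dots,x_n$, and satisfies
\begin{equation}\label{dec}
c(x)-c(y)=\sum c\Bigl(0,\frac{x_{i_1}-x_{j_1}}{y_{i_1}-y_{j_1}},\dots,
\frac{x_{i_n}-x_{j_n}}{y_{i_n}-y_{j_n}}\Bigr).
\end{equation}
The sum runs over the factorizations $(i_1j_1)\cdots(i_nj_n)=(0\,1)(0\,2)\cdots(0\,n)$ into transpositions for which no denominator vanishes. Then $c$ satisfies every linear relation among the motivic correlators $\mathrm{Cor}(x_0,\dots,x_n)$ over $k$.
\end{thm}

Relation \eqref{dec} is their decomposition relation. We have written the symbol of the correlator as a sum over factorizations; only its class modulo shuffles matters.

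In \S2 we show that linear extensions pass to radical extensions of the field. In \S3 we construct one over $\Q$ from torsion points of the universal elliptic curve. In \S4 we show that the leading term of an $F$-linear extension is a $\Z_\ell$-valued solution of \eqref{dec}, and that it is infinitely divisible. Together with \cite{MN}, this gives

\begin{maincor}
Let $n\ge4$, and let $\mathcal B_n^\nil$ be the quotient of $\widehat{\mathcal B}_n$ obtained by making its pure subgroup pro-nilpotent. Then $\Out(\widehat{\mathcal B}_n)$ and $G_\Q$ have the same image in $\Out(\mathcal B_n^\nil)$. They also have the same orbits on dessins d'enfants with nilpotent monodromy group.
\end{maincor}

\section{Generalities on linear extensions}

All fundamental groups are geometric and profinite, and we fix $\overline\Q\subset\C$. For a finite set $S$, let $\Ph_S$ be the pure braid group, that is, the fundamental group of the space of injections $S\to\C$. Let $\iota_S\in\Ph_S$ be the full twist. The group $\gt$ has a standard outer action on the $\Ph_S$, compatible with injections of sets, with $\iota_S\mapsto\iota_S^\lambda$. For $|S|\ge3$, the induced action on
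\[
\Ph_S/\langle\iota_S\rangle=\pi_1(\cM_{0,S\cup\{\infty\}})
\]
is faithful and extends the Galois action. It sends each Dehn twist to a conjugate of its $\lambda$-th power (\cite{Dr}, \cite{IM}).

Let $k\subset\overline\Q$, and let $V\neq0$ be a finite-dimensional $k$-vector space. Let $\Omega_V$ be the inverse limit of the complements of finitely many hyperplanes $\{h(v)=0\}$, $v\in V-\{0\}$, in the projective space of $k$-linear maps $h:V\to\C$. Put $\Pi_V=\pi_1(\Omega_V)$. An injection $W\to V$ induces a surjection $\Pi_V\to\Pi_W$. For finite $S\subset V$, restricting $h$ to $S$ gives $u_S:\Pi_V\to\Ph_S/\langle\iota_S\rangle$.

\begin{dfn}\label{def}
A \emph{$k$-linear extension} of $\sigma\in\gt$ is a family $\sigma_V\in\Out(\Pi_V)$ such that, up to inner automorphisms,
\begin{itemize}
\item[(L1)] it commutes with $\Pi_V\to\Pi_W$ for every linear injection $W\to V$;
\item[(L2)] $u_S\circ\sigma_V=\sigma\circ u_S$ for every finite $S\subset V$ with $|S|\geq 3$.
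\end{itemize}
\end{dfn}

Linear extensions can be composed and inverted, and each element of $G_k$ has a natural one.

Suppose $\dim V\ge2$. Let $H\subset V$ be a hyperplane and $v\notin H$. The lines of $V$ outside $H$ are spanned by the vectors $v-s$, $s\in H$. So $\Omega_V\to\Omega_H$ is a limit of locally trivial fibrations with fibers $\C-h(S_1)$, for $S_1\subset H$ finite. We obtain an exact sequence
\begin{equation}\label{fib}
1\to\Phi_H\to\Pi_V\to\Pi_H\to1,\qquad
\Phi_H=\varprojlim_{S_1}\pi_1(\C-h(S_1)).
\end{equation}
By induction, $\Pi_V$ is center-free and the universal pro-cover of $\Omega_V$ is acyclic with finite coefficients.

\begin{lem}\label{inertia}
Each representative of $\sigma_V$ preserves $\Phi_H$. It sends the loop around each puncture of the fiber, including $\infty$, to a $\Phi_H$-conjugate of its $\lambda$-th power.
\end{lem}

\begin{proof}
The first claim is (L1). The map $u_{S_1\cup\{v\}}$ identifies $\pi_1(\C-h(S_1))$ with the kernel of forgetting $v$, and the loops in question with Dehn twists. The pure mapping class group preserves the conjugacy class of each such loop in this kernel. Now apply (L2) and pass to the limit.
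\end{proof}

We also need Smith theory, much as torsion is used in \cite{LS}.

\begin{lem}\label{smith}
Let $X$ be a limit of smooth connected complex varieties along open immersions, whose universal pro-cover $\widetilde X$ is acyclic modulo $p$. Let $a$ be an automorphism of $X$ of prime order $p$. Then every lift $\tilde a$ of order $p$ has a non-empty connected fixed locus in $\widetilde X$.

Consequently, the $\pi_1(X)$-conjugacy classes of such lifts correspond bijectively to the components of $X^a$. The centralizer of $\tilde a$ in $\pi_1(X)$ is the image of the fundamental group of its component.
\end{lem}

\begin{proof}
Write $\widetilde X=\varprojlim Y_j$ with varieties $Y_j$ on which $\tilde a$ acts. For $m>2\dim X$, the localization theorem \cite[Ch.~VII]{Bre} gives
\[
H^m_{\Z/p}(Y_j,\mathbb F_p)\cong\bigoplus_i H^i(Y_j^{\tilde a},\mathbb F_p).
\]
The direct limit of the left side is $H^m(\Z/p,\mathbb F_p)=\mathbb F_p$. This proves the first claim. For the rest, note that each point of $\widetilde X$ over $X^a$ is fixed by exactly one lift.
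\end{proof}

\begin{prop}\label{radical}
Let $k'=k(a)$, where $a\notin k$ and $a^p\in k$ for a prime $p$. If $\sigma$ has a $k$-linear extension, there is $\tau\in G_k$ such that the $k$-linear extension of $\tau^{-1}\sigma$ is induced by a $k'$-linear one.
\end{prop}

\begin{proof}
Let $V$ be a $k'$-space and $V_0$ the underlying $k$-space. Multiplication by $a$ is an automorphism of $\Omega_{V_0}$ of order $p$. Its fixed locus has one component $\Omega_{V,j}$ for each $k$-embedding $j:k'\to\C$, consisting of the $j$-semilinear maps $h$. For the given inclusion $j_0$, this component is $\Omega_V$.

The map $\pi_1(\Omega_{V,j})\to\Pi_{V_0}$ is injective, by induction on $\dim V$. Indeed, the fiber group in \eqref{fib} maps isomorphically onto the kernel of $\Pi_{H_0\oplus kv}\to\Pi_{H_0}$.

The lifts of $a$ act faithfully on $\Pi_{V_0}$, because this group is center-free. By (L1), $\sigma_{V_0}$ commutes with $a$ in $\Out(\Pi_{V_0})$, so it permutes the lifts of order $p$. By Lemma \ref{smith}, it induces an outer isomorphism $\Pi_V\to\pi_1(\Omega_{V,j})$ for some $j$.

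For a $k'$-linear injection $W\to V$, the map $\Omega_{V_0}\to\Omega_{W_0}$ commutes with $a$ and preserves the labels $j$. Hence $j$ is independent of $V$, and these outer isomorphisms are functorial. Choose $\tau\in G_k$ with $\tau j_0=j$. Then $\tau^{-1}\sigma$ induces outer automorphisms of the $\Pi_V$ satisfying (L1). They satisfy (L2) because $u_S$ factors through $\Pi_{V_0}$. If $V=W\otimes_kk'$, the map $\Pi_V\to\Pi_W$ also factors through $\Pi_{V_0}$. So the new extension induces the old one.
\end{proof}

\section{Special case $k=\Q$}

This section is devoted to the following

\begin{prop}\label{rational}
Every $\sigma\in\gt$ has a $\Q$-linear extension.
\end{prop}

After multiplying $\sigma$ by a Galois element, we may assume $\lambda=1$.

Let $\cE\to\cM_{1,1}$ be the universal elliptic curve, with fiber $E=\mathbb R^2/\Z^2$. Put $G=\pi_1(\cM_{1,1})$ and $A=H_1(E,\zh)$. The zero section splits $\pi_1(\cE)$ as $A\rtimes G$. For a finite set $S\ne\emptyset$, put $\Gamma_S=\pi_1(\cM_{1,S})$, and let $\Delta_S$ be the kernel of $\Gamma_S\to G$. A disc containing $S$ gives $\Ph_S\subset\Delta_S$. We use two known facts.
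\begin{itemize}
\item[(E1)] $\sigma$ induces outer automorphisms of the $\Gamma_S$, compatible with injections of sets. Some representative preserves $\Ph_S$ and acts on it in the standard way \cite{B2}.
\item[(E2)] Let $\mu\in\Gamma_S$ be a product of non-zero integral powers of the twists about the curves of a multicurve. Then the centralizer of $\mu$ lies in the closure of the stabilizer of the multicurve, and this closure is the profinite completion of the stabilizer (\cite[\S5]{HM}, \cite{B1}, with the congruence subgroup property \cite{As}).
\end{itemize}
In particular, the centralizer of $\iota_S$ in $\Delta_S$ is $\Ph_S$. The mapping classes supported outside the disc centralize $\Ph_S$, and they generate a subgroup whose closure maps onto $G$.

First let $|S|=2$, so that $\cM_{1,S}=\cE-\{0\}$ and $\iota_S$ is the commutator of a basis of $\Delta_S$. A representative of $\sigma$ fixing $\iota_S$ acts on $A=\Delta_S^{\rm ab}$ with determinant $1$. Modifying it by a class supported outside the disc, we may assume that it is trivial on $A$. Let $\sigma_G$ be the induced automorphism of $G$. It is trivial on the quotient $\mathrm{SL}_2(\zh)$. The centralizer of $\iota_S$ maps onto the zero section, so the induced automorphism of $A\rtimes G$ is $(1,\sigma_G)$.

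For general $S$, call a representative $\sigma_S$ \emph{normalized} if it induces $\sigma_G$ on $G$ and the identity on the quotient $A^S/A$ of $\Delta_S$. Such representatives exist. Indeed, choose one that induces the above automorphism for one pair of points of $S$. The center of $G$ is $\pm1$, so it acts on each difference of two coordinates in $A^S/A$ by a sign. By linearity all these signs are $+1$.

For the same reason, normalized representatives are unique up to $\Delta_S$-conjugacy. Hence they are compatible with injections of sets up to such conjugacy. One of them fixes $\iota_S$ and acts on $\Ph_S$ in the standard way.

Suppose that the points of $S\subset E$ have distinct first coordinates and distinct second coordinates. Draw one horizontal circle between any two consecutive points. A product of non-zero powers of the twists about all these circles is a \emph{full horizontal multitwist}. Define \emph{full vertical multitwists} likewise.

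\begin{lem}\label{two}
No non-trivial element of $\Delta_S$ commutes with both a full horizontal and a full vertical multitwist.
\end{lem}

\begin{proof}
The horizontal circles form a pants decomposition. By (E2), an element of $\Delta_S$ commuting with the first multitwist is a product of $\zh$-powers of the twists about these circles, with exponent sum zero. Such an element pushes the points horizontally. It is determined by its image in $A^S/A$, and this image is horizontal. By symmetry the image is also vertical, so it is zero.
\end{proof}

Call a configuration $P:S\to E$ \emph{special} if it consists of torsion points of the form $(t,t)$. Let $G_P\subset G$ be its stabilizer. The linear action on $E$ gives a section $s_P:G_P\to\Gamma_S$, defined up to $\Delta_S$-conjugacy. The image of any open subgroup of $G_P$ contains full multitwists of both kinds. By Lemma \ref{two},
\begin{equation}\label{rigid}
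\text{such an image has trivial centralizer in }\Delta_S .
\end{equation}

\begin{lem}\label{torsion}
For special $P$, the sections $\sigma_S\circ s_P$ and $s_P\circ\sigma_G$ are $\Delta_S$-conjugate.
\end{lem}

\begin{proof}
By \eqref{rigid}, it suffices to check this on an open normal subgroup of $G_P$. Adding points, we may therefore assume that $S=\Z/N\Z$ with $N\geq3$, and $P(i)=i\,e$ with $e=(1/N,1/N)$.

Let $X$ be the space of injections $S\to E$ modulo translation, so that $\pi_1(X)=\Delta_S$. Let $\rho$ be the cyclic shift. Its fixed points are the configurations $P':i\mapsto i\,e'$, where $e'$ has order $N$.

For $d\mid N$, a component of the fixed locus of $\rho^d$ parametrizes $d$ points that are distinct modulo a given finite subgroup of $E$. It is an iterated fibration in punctured tori. Its fundamental group injects into $\Delta_S$, as one sees by forgetting one orbit at a time. So we can apply Lemma \ref{smith} one prime at a time. It shows that the $\Delta_S$-classes of lifts $\tilde\rho$ of order $N$ correspond to the points $P'$, and that $\tilde\rho$ has trivial centralizer in $\Delta_S$. The centralizer of $\tilde\rho$ in $\Gamma_S$ is then $s_{P'}(G_{P'})$.

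Since $\sigma_S$ commutes with $\rho$ up to $\Delta_S$-conjugacy, it permutes these lifts. Thus $\sigma_S s_P$ is conjugate to $s_{P'}\sigma_G$ for some $P'$. Project to $A\rtimes G$ by the difference of two consecutive points. There $s_P$ becomes the cocycle $g\mapsto(g-1)\tilde e$, where $\tilde e\in A\otimes\Q$ lifts $e$, and this cocycle is fixed by $(1,\sigma_G)$. Its class determines $e$, because open subgroups of $G$ have no invariants in $A\otimes\Q$. Hence $P'=P$.
\end{proof}

For a lattice $M$, let $\cE_M=\Hom(M,\cE)$, a family over $\cM_{1,1}$. We define certain open subsets $U\subset\cE_M$, called \emph{towers}, by induction on the rank. For $M=0$, take $U=\cM_{1,1}$. For $M=M_1\oplus\Z m$, take
\begin{equation}\label{tower}
U=\{(z,w)\in U_1\times_{\cM_{1,1}}\cE\mid nw\notin z(S)\}.
\end{equation}
Here $U_1\subset\cE_{M_1}$ is a tower, $n\ge1$, and $S\subset M_1$ is a finite set containing $0$ on which every $z\in U_1$ is injective. For any such decomposition of $M$, towers are cofinal among the complements of finitely many divisors $\{z(m')=0\}$, $m'\in M-\{0\}$.

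Let $\Delta_U$ be the kernel of $\pi_1(U)\to G$. Let $\iota_U\in\Delta_U$ be the scalar rotation about the origin of $\cE_M$. If all $z\in U$ are injective on a finite set $T\subset M$, we have a map $u_T:\pi_1(U)\to\Gamma_T$, and it sends $\iota_U$ to $\iota_T$. Special points $P\in U$ and their sections $s_P$ are defined as before.

Call an automorphism $\alpha$ of $\pi_1(U)$ over $\sigma_G$ \emph{good} if $\alpha s_P$ is $\Delta_U$-conjugate to $s_P\sigma_G$ for all special $P\in U$. The next lemma is the key step. It transfers equivariance from torsion points to whole families.

\begin{lem}\label{density}
If $\alpha$ is good, then $u_T\alpha$ and $\sigma_Tu_T$ are $\Delta_T$-conjugate.
\end{lem}

\begin{proof}
Assume $|T|\ge2$, and put $\beta=\sigma_T^{-1}u_T\alpha$. By Lemma \ref{torsion}, $\beta$ and $u_T$ are $\Delta_T$-conjugate on each special section.

Choose a surjection $a:M\to\Z$ that is injective on $T$. Choose a tower $U'\subset U$, fibered over $U_1'\subset\cE_{\ker a}$, and a special point $z\in U'_1$. Let $\Phi\subset\pi_1(U)$ be the image of the fundamental group of the fiber over $z$. It is a normal subgroup, since $\pi_1(U')\to\pi_1(U)$ is onto.

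We claim that in any finite quotient $Q$ of $\pi_1(U)$, the image of some special section contains the image of $\Phi$. For suitable $n$, the fiber over $z$ contains $E-E[n]$. So $U'$ receives a map from the family $\cE-\cE[n]$ over the cover of $\cM_{1,1}$ defined by $G_z$. Multiplication by $n$ identifies the fundamental group of this family with an open subgroup $\Lambda$ of $\Gamma=\pi_1(\cE-\{0\})$. Let $K\subset\Lambda$ be an open normal subgroup of $\Gamma$ that dies in $Q$.

Let $N\ge3$ be a multiple of $[\Gamma:K]$, and put $e=(1/N,1/N)$. The matrix
$\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$
fixes $e$, and its class in $\Gamma$ is $t_1t_2^{N-1}$. Here $t_1,t_2$ are the twists about the two horizontal circles separating $0$ from $e$; they do not depend on $N$. Modulo $K$, this class equals $t_1t_2^{-1}$, the horizontal generator of $\Delta=\pi_1(E-\{0\})$. The same holds vertically. Hence $s_e(G_e)K\supset\Delta$.

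For the special point $P=(z,(1/Nn,1/Nn))$, the section $s_P$ is the part of $s_e$ lying in $\Lambda$. So $s_P(G_P)K\supset\Delta\cap\Lambda$. The last group maps onto $\Phi$, and the claim follows.

By the claim, $\beta|_\Phi$ and $u_T|_\Phi$ are $\Delta_T$-conjugate in every finite quotient of $\Gamma_T$. By compactness, we may assume that they are equal. Since $\Phi$ is normal, $u_T(g)^{-1}\beta(g)\in\Delta_T$ centralizes $u_T(\Phi)$ for every $g$.

Now move along a general horizontal circle in the fiber over $z$. The points of $T$ travel horizontally at distinct heights, with the distinct speeds $a(t)$, $t\in T$. The resulting element of $u_T(\Phi)$ is a full horizontal multitwist, whose exponents are the differences of consecutive speeds. A vertical circle through the same base point gives a full vertical multitwist. By Lemma \ref{two}, $\beta=u_T$.
\end{proof}

\begin{lem}\label{exist}
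\textup{(i)} Every tower $U$ has a good automorphism fixing $\iota_U$. The centralizer $\Lambda_U$ of $\iota_U$ in $\Delta_U$ is the fundamental group of the complement in $\Hom(M,\C)$ of the hyperplanes tangent to the boundary of $U$ at the origin.

\textup{(ii)} Let $j:\pi_1(U)\to\pi_1(U')$ come from a map of towers induced by an injection $M'\to M$. If $\alpha$ and $\alpha'$ are good, then $j\alpha$ and $\alpha'j$ are $\Delta_{U'}$-conjugate.
\end{lem}

\begin{proof}
(i) We use induction and the notation of \eqref{tower}. Put $S^+=S\cup\{nm\}$ and $Y=U_1\times_{\cM_{1,S}}\cM_{1,S^+}$. The map $(z,w)\mapsto(z,nw)$ is a finite \'etale cover $U\to Y$, and
\[
\pi_1(Y)=\pi_1(U_1)\times_{\Gamma_S}\Gamma_{S^+}.
\]
The subgroup $\pi_1(U)$ is the inverse image of $nA\rtimes G$ under the map $\pi_1(Y)\to A\rtimes G$ given by the last coordinate.

Let $\alpha_1$ be a good automorphism of $\pi_1(U_1)$ fixing $\iota_{U_1}$. By Lemma \ref{density}, it lies over a normalized $\sigma_S$, which fixes $\iota_S$. Since $\Ph_{S^+}\to\Ph_S$ is onto, $\sigma_S$ lifts to a normalized $\sigma_{S^+}$ fixing $\iota_{S^+}$. The pair $\alpha=(\alpha_1,\sigma_{S^+})$ acts on $\pi_1(Y)$ and induces $(1,\sigma_G)$ on $A\rtimes G$. So it preserves $\pi_1(U)$, and it fixes $\iota_U=(\iota_{U_1},\iota_{S^+})$.

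Let $P\in U$ be special. In each of the two factors, $\alpha s_P$ is conjugate to $s_P\sigma_G$, by induction and Lemma \ref{torsion}. By \eqref{rigid}, the two conjugating elements have the same image in $\Delta_S$. They therefore define an element $g\in\pi_1(Y)$. In $A\rtimes G$ the two sections are equal. So the image of $g$ in $A$ is fixed by $G_P$, and is zero. Thus $g\in\Delta_U$, and $\alpha$ is good.

Finally, the centralizer of $\iota_U$ in the kernel of $\pi_1(Y)\to G$ is $\Lambda_{U_1}\times_{\Ph_S}\Ph_{S^+}$. This group lies in $\pi_1(U)$, and it is the fundamental group of the tangent arrangement.

(ii) After conjugation, $j\alpha$ and $\alpha'j$ agree on one special section. Let $T=S^+\subset M'$ be the set attached to any stage of the tower $U'$. By Lemma \ref{density}, $u_Tj\alpha$ and $u_T\alpha'j$ are $\Delta_T$-conjugate. By \eqref{rigid}, the conjugating element is trivial. These maps $u_T$ are jointly injective on $\pi_1(U')$, so $j\alpha=\alpha'j$.
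\end{proof}

\begin{proof}[Proof of Proposition \ref{rational}]
Restrict the automorphisms of Lemma \ref{exist} (i) to $\Lambda_U$. In (ii), if $\alpha$ and $\alpha'$ fix $\iota_U$ and $\iota_{U'}$, the conjugating element lies in $\Lambda_{U'}$. We thus obtain compatible outer automorphisms of the groups $\Lambda_U/\langle\iota_U\rangle$. The limit of these groups over all towers in $\cE_M$ is $\Pi_{M\otimes\Q}$.

By compactness we get outer automorphisms of the $\Pi_V$, compatible with injections of lattices. This gives (L1), because scalars act trivially on $\Omega_V$. Property (L2) follows from Lemma \ref{density} and (E1).
\end{proof}

\section{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem \textup{B (i)}]
Write $F$ as the union of a chain $\Q=k_0\subset k_1\subset\cdots$ of extensions as in Proposition \ref{radical}. Starting from Proposition \ref{rational}, we obtain successive elements $\tau_i\in G_{k_i}$, and a $k_j$-linear extension of $(\tau_0\cdots\tau_{j-1})^{-1}\sigma$ for every $j$. The $\tau_i$ may be chosen in any way compatible with that proposition; let $\tau$ be a limit point of the products $\tau_0\cdots\tau_i$. Then $\tau^{-1}\tau_0\cdots\tau_{j-1}\in G_{k_j}$. Composing with the natural extension of this element gives a $k_j$-linear extension of $\tau^{-1}\sigma$, and these are compatible as $j$ varies. For an $F$-space $V$, the group $\Pi_V$ is the inverse limit of the corresponding groups over the $k_j$. By compactness we obtain an $F$-linear extension.
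\end{proof}

We turn to (ii). Fix an $F$-linear extension $(\sigma_V)$ of $\sigma=(\lambda,f)$.

First let $V$ be a plane. By Lemma \ref{inertia}, $\sigma_V$ acts on the quotient $\pi_1(\mathbb G_m)=\zh$ of $\Pi_V$ by $\lambda$. By (L1), it commutes with the rotations by $\mu_N\subset F^\times$. Since $\Pi_V$ is center-free, $\sigma_V$ extends to the orbifold group $\pi_1[\Omega_V/\mu_N]$, acting trivially on the quotient $\mu_N$. It then acts on $\pi_1(\mathbb G_m/\mu_N)=\frac1N\zh$ by $\lambda$, and trivially modulo $\zh$. So $\lambda\equiv1\pmod N$ for all $N$, that is, $\lambda=1$.

Fix a prime $\ell$. Let $\gamma_n$ denote the lower central series of $\Pi_V^{(\ell)}$, and $\fp_V$ its graded Lie algebra. We recall its structure \cite{FR}; infinite sums converge in the profinite topology.
\begin{itemize}
\item $\fp_V$ is generated by elements $e_L$ of degree one, indexed by the lines $L\subset V$.
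\item For a subspace $K$, put $z_K=\sum_{L\subset K}e_L$, and let $\fq_K$ be the closed subalgebra generated by the $e_L$ with $L\subset K$. Then $[z_K,\fq_K]=0$ and $z_V=0$.
\item For a hyperplane $H$, the sequence \eqref{fib} stays exact on graded Lie algebras. The kernel $\ff_H$ of $\fp_V\to\fp_H$ is the completed free Lie algebra over $\Z_\ell$ on the $e_L$ with $L\not\subset H$.
\end{itemize}
The element $z_H=-\sum_{L\not\subset H}e_L$ belongs to a basis of $\ff_H$. It follows that the centralizer of $z_H$ in $\fp_V$ is $\fq_H$, and that $\fq_H/\Z_\ell z_H=\fp_H$. Also, $\fp_V$ is center-free.

Let $K\subset H$ have codimension two in $V$. For each hyperplane $H'\supset K$, put $E_{H'}=z_{H'}-z_K$. Let $\ff_H^K\subset\ff_H$ be the closed subalgebra generated by the $E_{H'}$ with $H'\ne H$. If $W$ is a complement to $K$, the map $\fp_V\to\fp_W$ sends $E_{H'}$ to $e_{H'\cap W}$ and restricts to an isomorphism $\ff_H^K\to\fp_W$.

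\begin{lem}\label{central}
The centralizer of $z_K$ in $\ff_H$ is $\ff_H^K$. In degrees $\ge2$, its centralizer in $\fp_V$ is $\fq_K+\ff_H^K$.
\end{lem}

\begin{proof}
For $L\not\subset H$ we have $[z_K,e_L]=[e_L,E_{K+L}]$. Pass to a quotient of $\ff_H$ with finitely many generators, and to its free associative algebra. Take as free generators the non-zero $E_{H'}$ and all but one of the $e_L$ occurring in each of them. The derivation $\ad z_K$ kills the $E$'s.

Suppose that an element involves some $e_L$. Among its words that do so, consider those with the longest initial segment of $E$'s. The derivation lengthens this segment by one letter, injectively, and no other term yields so long a segment. So the element is not killed. This proves the first claim. For the second, project to $\fp_H$, where the centralizer of $z_K$ is $\fq_K$.
\end{proof}

We prove by induction on $n\ge1$ that every $\sigma_V$ has a representative acting trivially on $\Pi_V^{(\ell)}/\gamma_{n+1}$. By compactness, this implies (ii). The case $n=1$ follows from Lemma \ref{inertia}.

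Assume the statement for $n$. Such a representative induces a derivation $\delta$ of $\fp_V$ of degree $n$, well defined up to inner derivations. These classes $[\delta_V]$ are compatible with injections. We must show that they vanish.

By Lemma \ref{inertia}, $\delta(e_L)\in[e_L,\ff_H]$ for $L\not\subset H$, and $\delta(z_H)\in[z_H,\ff_H]$. So we can choose $\delta$ in its class with $\delta(z_H)=0$. It then preserves $\fq_H$ and induces a representative of $[\delta_H]$ on $\fp_H$. Adjusting by an element of $\fq_H$, we can also arrange $\delta(z_K)=0$ for a given hyperplane $K$ of $H$.

\begin{lem}\label{planes}
If $[\delta_W]=0$ for planes $W$, then $[\delta_V]=0$ for all $V$.
\end{lem}

\begin{proof}
By induction on $\dim V$, we may assume that $\delta$ kills $\fq_H$. For each hyperplane $K\subset H$, it preserves $\ff_H^K\cong\fp_W$ by Lemma \ref{central}. There it is inner, so it is $\ad b_K$ for some $b_K\in\ff_H^K$ of degree $n$. This $b_K$ commutes with the image of $z_H$ in $\fp_W$, and $\ad z_H$ preserves $\ff_H$.

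Take finitely many lines $L\not\subset H$, at least two. Choose $K$ so that the hyperplanes $K+L$ are distinct. Then $\ff_H^K$ maps onto the quotient of $\ff_H$ that is free on these $e_L$, and the derivation $\delta$ descends to this quotient. Since $\delta(z_H)=0$, it acts there as $m\ad z_H$ for some $m\in\Z_\ell$, with $m=0$ if $n\geq2$. The scalar $m$ is independent of the chosen lines. So $\delta=m\ad z_H$ on $\ff_H$, and also on $\fq_H$.
\end{proof}

\begin{lem}\label{vanish}
For a plane $W$ we have $[\delta_W]=0$.
\end{lem}

\begin{proof}
\emph{The case $n=1$.} Write $\delta(e_s)=[e_s,\sum_ta_{st}e_t]$, with $s,t\in\mathbb P^1(F)$. For $\{s,s'\}$ disjoint from $\{t,t'\}$, put
\[
\kappa(s,s';t,t')=a_{st}-a_{st'}-a_{s't}+a_{s't'} .
\]
This depends only on $[\delta_W]$, so it is $\mathrm{PGL}_2(F)$-invariant. Hence $t\mapsto\kappa(0,\infty;t,1)$ is a homomorphism $F^\times\to\Z_\ell$. It is zero because $F^\times$ is divisible. So $\kappa=0$, which means that $\delta$ is inner.

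\emph{The case $n\geq2$.} Let $\dim V=n$. For hyperplanes $H,H'$, choose $\delta$ and $\delta'=\delta+\ad b$ in $[\delta_V]$ with $\delta(z_H)=\delta'(z_{H'})=0$. Then $b=b(H,H')$ is well defined modulo $\fq_H+\fq_{H'}$, and we may take $b\in\ff_H$. Modulo the sum of all the $\fq_H$, it is $\mathrm{GL}(V)$-equivariant and satisfies
\[
b(H,H')+b(H',H'')=b(H,H'').
\]

Let $v=(v_0,\dots,v_n)$ be an affine basis of $V$. The map $u_{\{v_0,\dots,v_n\}}$ sends $\fp_V$ to the Lie algebra of the pure braid group modulo its center. It sends the generator attached to $v_i-v_j$ to the standard generator $t_{ij}$, and all other $e_L$ to $0$. In degree $n$, compose it with the representation $t_{ij}\mapsto(ij)$ in $\Z_\ell[\mathfrak S_{n+1}]$, and take the coefficient of the cycle $(0\,1)\cdots(0\,n)$. This defines a functional $\omega_v$, which is unchanged by cyclic rotation of $v$.

In a factorization of this cycle into $n$ transpositions $(ij)$, the vectors $v_i-v_j$ form a basis. So $\omega_v$ kills every $\fq_H$. Suppose that $v_0=0$, $H=\ker h$ and $h(v_i)=1$ for $i\ge1$. Then for $b\in\ff_H$,
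\begin{equation}\label{coef}
\omega_v(b)\ \text{ is the coefficient of the word } e_{Fv_1}\cdots e_{Fv_n}\text{ in } b .
\end{equation}

For non-constant $x\in F^{n+1}$, let $h_x$ be the linear form with $h_x(v_i-v_j)=x_i-x_j$, and let $H_x=\ker h_x$. Put $o=(0,1,\dots,1)$ and
\[
c(x)=\omega_v\bigl(b(H_o,H_x)\bigr)\in\Z_\ell .
\]
By equivariance, $c$ does not depend on $v$. We check the hypotheses of Theorem \ref{KRS}.
\begin{itemize}
\item $c$ is invariant under translation and under scaling, because $H_x$ is.
\item It satisfies the shuffle relations by \eqref{coef}, because $b$ is a Lie element.
\item We have $c(x)-c(y)=\omega_v(b)$, where $b=b(H_y,H_x)\in\ff_{H_y}$. Let $w_1,\dots,w_n$ be independent vectors with $h_y(w_r)=1$. By \eqref{coef}, the coefficient of $e_{Fw_1}\cdots e_{Fw_n}$ in $b$ is $c(0,h_x(w_1),\dots,h_x(w_n))$. Substituting this in $\omega_v(b)$ gives \eqref{dec}.
\item Rotating $x$ amounts to rotating $v$. This changes only the reference hyperplane $H_o$, so it changes $c(x)$ by a constant. After $n+1$ rotations we return to $c(x)$, so the constant is zero.
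\end{itemize}
By Theorem \ref{KRS}, applied over the number fields in $F$, the function $c$ satisfies the distribution relation
\[
c(0,x_1^N,\dots,x_n^N)=\sum_{\zeta\in\mu_N^n}c(0,\zeta_1x_1,\dots,\zeta_nx_n).
\]
For motivic correlators, this relation expresses the functoriality of the motivic fundamental groupoid under $t\mapsto t^N$ (cf.\ \cite{DG}).

The summands are constant on the orbits of the free diagonal action of $\mu_N$. So the sum lies in $N\Z_\ell$. Every element of $F$ is an $N$-th power for every $N$. Hence $c=0$. (For similar uses of roots, compare \cite{AI} and \cite{DS}.)

Now fix a decomposition $V=K\oplus W$, and distinct hyperplanes $H,H'\supset K$. Choose $\delta$ and $\delta'=\delta+\ad b$ as above, both killing $z_K$. By Lemma \ref{central}, $b=b_1+b_2$ with $b_1\in\fq_K$ and $b_2\in\ff_H^K$. Then $b_2$ is another choice of $b(H,H')$. Since $c=0$, every word in independent lines has coefficient zero in $b_2$.

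Any word $E_{H_1}\cdots E_{H_n}$ in which the $H_r$ are not all equal contains a word in independent lines in its expansion. Words with all $H_r$ equal do not occur in a Lie element of degree $\ge2$. Hence $b_2=0$.

So $\delta$ and $\delta'$ induce the same derivation of $\fp_W$, and it kills both $e_{H\cap W}$ and $e_{H'\cap W}$. Keeping $\delta$ fixed and varying $H'$, we see that this derivation is zero.
\end{proof}

Lemmas \ref{planes} and \ref{vanish} complete the induction, and with it the proof of Theorem B. \qed

\begin{proof}[Proof of Theorem \textup{A}]
By Theorem B (i), we may assume that $\sigma=(\lambda,f)$ has an $F$-linear extension. Then $\lambda=1$, and we must show that $f$ is trivial in each $K_N^{(\ell)}$.

We first compare $\sigma_V$ with the standard action on $K_N$. Let $V=F^3$, and write the points of $\Omega_V$ as $(1:s:t)$. Let
\[
X=\{(s,t)\mid s^N,t^N\notin\{0,1\},\ s^N\neq t^N\}.
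\]
It is a $\mu_N^2$-cover of $\cM_{0,5}$. By Lemma \ref{inertia}, $\sigma_V$ descends to an outer automorphism $\sigma_X$ of $\pi_1(X)$ that fixes the conjugacy class of each meridian. By (L1), $\sigma_X$ commutes with $\mu_N^2$. Since $\pi_1(X)$ is center-free, $\sigma_X$ extends to $\pi_1(\cM_{0,5})$. The extension is trivial on the abelianization. As $\Out(\pi_1(\cM_{0,5}))=\gt\times\mathfrak S_5$ by \cite[Corollary C]{HMM}, it is an element $\sigma'\in\gt$.

Let $\beta$ be a representative of $\sigma'$ that acts in the standard way on the local group $\Ph_3$ at the point $(1,1)$. This group lies in $\pi_1(X)$. The restriction of $\beta$ to $\pi_1(X)$ differs from $\sigma_X$ by a deck transformation. Both preserve the classes of the meridians of $s=1$ and $t=1$, so this deck transformation is trivial. Now apply (L2) to the standard basis $S$ of $V$. On $\Ph_3$, the map $u_S$ is the quotient by the center. Therefore $\sigma'=\sigma$.

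Project to the coordinate $s$. The outer automorphism of $K_N$ induced by $\sigma_{F^2}$ is thus the restriction of some representative of the outer class of $\sigma$ on $\Fh$. It preserves the $K_N$-conjugacy class of $y$. So does the representative $x\mapsto x$, $y\mapsto f^{-1}yf$. Hence the two agree in $\Out(K_N)$.

By Theorem B (ii), the latter representative acts on the free pro-$\ell$ group $K_N^{(\ell)}$ as a conjugation. The conjugating element commutes with the basis element $x^N$, so it is a power of $x^N$. Since $y$ is also a basis element, we get $f=y^b(x^N)^a$ in $K_N^{(\ell)}$, with $a,b\in\Z_\ell$. As $f\in[\Fh,\Fh]$, we have $a=b=0$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{C}]
By \cite[Theorem B]{MN}, every outer automorphism of $\widehat{\mathcal B}_n$ comes from a pair $(\lambda,f)\in\gt$. Drinfeld's formula for this action involves $f$ only through its values on pairs of pure braids. So the action on $\mathcal B_n^\nil$ depends only on $\lambda$ and on the image of $f$ in $K_1^\nil$. The same holds for the action on finite $\Fh$-sets with nilpotent monodromy. Now apply Theorem A with $N=1$.
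\end{proof}

\end{document}
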